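\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\finproof}{{\hfill \rule{5pt}{5pt}}\medskip}
\newcommand{\tr}{\mathop{\rm tr}}
\newcommand{\sgn}{\mathop{\rm sgn}}
\newcommand{\cQ}{{\cal Q}}
\newcommand{\vt}{\vartheta}
\newcommand{\stat}[2]{\medskip\noindent{\bf #1} {\it #2}\medskip}
\newcommand{\pf}{\noindent{\it Proof:} }

\begin{document}

\begin{center}
{\LARGE Central charge and boundary exponents of the\\[2mm]
critical Potts model from the blob algebra}

\vspace{5mm}
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Solutions of the reflection equation built from the blob algebra are used to
prove the conformal finite size formula for the critical $Q$-state Potts model
on strips of the square lattice, for every real $0<Q\le 4$. Loops touching one
side of the strip may carry a modified weight. In each sector with a fixed
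number of defects we identify the Bethe roots of the leading eigenvalue and
compute its $1/N$ correction, with no hypothesis on the location of the roots.
This gives the central charge, the boundary weights $h_{1,1+j}$, and the
continuous families $h_{r,r\pm j}$ predicted by Jacobsen and Saleur. As a
consequence, for wide strips we obtain the exact decay rate of the probability
that $k$ clusters cross lengthwise. For bond percolation and $k=1$ it is
$\pi/3$ per unit aspect ratio.
\end{abstract}

\section{Introduction}

Conformal invariance makes a sharp prediction for a critical lattice model on
a strip \cite{cardy,bcn}. If the strip has width $N/2$, the leading eigenvalue
$\Lambda_N$ of the transfer matrix in a given sector should satisfy
\begin{equation}
\log\Lambda_N=Nf+f_s-\frac{2\pi}{N}\Big(h-\frac{c}{24}\Big)+o(N^{-1}).
\label{cft}
\end{equation}
Here $f$ and $f_s$ are non-universal, $c$ is the central charge and $h$ is a
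boundary conformal weight. The critical Potts model is equivalent to a model of
loops of weight $n=\sqrt Q=2\cos\gamma$ on $N$ strands \cite{bkw}. Its sectors
are labelled by the number $j$ of defects, that is of lines running along the
whole strip. With
\begin{equation}
c=1-\frac{6\gamma^2}{\pi(\pi-\gamma)},\qquad
h_{r,s}=\frac{(\pi r-(\pi-\gamma)s)^2-\gamma^2}{4\pi(\pi-\gamma)},
\label{kac}
\end{equation}
the expected weight for free boundaries is $h_{1,1+j}$ \cite{cardy,saba}.
Jacobsen and Saleur \cite{js} (see also \cite{nrg}) gave the weight
$y=\sin (r+1)\gamma/\sin r\gamma$ to loops touching the left side. They
predicted $h=h_{r,r\pm j}$ for real $r$, the sign depending on whether or not
the first defect may touch that side.

These predictions have been confirmed by Bethe ansatz and functional equation
calculations, see e.g.\ \cite{hqb,owba,mkp,cgjs}. Such calculations take the
pattern of roots or zeros of the leading state as an input. Complete solutions
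exist at the free fermion points $Q=2$ and $Q=0$ (see e.g.\ \cite{pera}). For
the periodic interacting chain, Kozlowski \cite{koz} proved the condensation of
the roots. In the critical regime he also justified the finite size expansion
at non-zero magnetization, where the roots stay bounded. The free energy of the
six-vertex model near zero magnetization is treated in \cite{dkkmt}, and the
Gaussian scaling limit of its height function in the plane, for a range of
anisotropies, in \cite{dklm}. Formula (\ref{cft}) concerns zero magnetization,
where the $1/N$ term comes from roots that escape to infinity. To our knowledge
it has not been proved for general $Q$, even with free boundaries.

We approach the problem by the method of Doikou \cite{doikou}, which builds on
\cite{lema,doma}. A solution of the reflection equation is written in terms of
the boundary generator of a quotient of the $B$-type Hecke algebra. It is then
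dressed into a double row transfer matrix, whose asymptotics in the spectral
parameter yield boundary charges. In \cite{doikou} this serves to exhibit
symmetries. What we use is that the construction does not depend on the
representation. We can therefore take positivity from the loop representation
and spectral information from the spin representation. The weight $h$ will also
be read off at infinite spectral parameter.

The loop model is defined in section 2. In section 3 we show that every
admissible solution of the Bethe equations gives an eigenvalue in the
prescribed sector. In section 4 we construct the solution that belongs to the
leading eigenvalue and prove (\ref{cft}). The main result is Proposition 4.3.
It covers every $j$ and both signs, for all $y>0$ if $0<Q<4$ and for all $y>1$
if $Q=4$. Two calculations are placed in the appendices.

\section{The loop model}

We recall the algebra and its link representations, and check that the leading
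eigenvalue is simple.

\subsection{The blob algebra}

\stat{Definition 2.1.}{The blob algebra ${\cal B}_N(n,y)$ \cite{masa} is
generated by $b,e_1,\dots,e_{N-1}$ with
\begin{equation}
e_i^2=ne_i,\qquad e_ie_{i\pm1}e_i=e_i,\qquad b^2=b,\qquad e_1be_1=ye_1,
\end{equation}
and $[e_i,e_k]=0$ for $|i-k|>1$, $[b,e_i]=0$ for $i>1$.}

This is a quotient of the $B$-type Hecke algebra. It has a basis of
Temperley--Lieb diagrams decorated with blobs, where $b$ places a blob on the
first strand.

Let $j\ge0$ and $N=j+2M$ with $M\geq 1$. A {\it link state} consists of $M$
non-crossing arcs and $j$ unpaired points, the defects, on $N$ points of a
line. No arc may enclose a defect. An arc may carry a blob if it lies to the
left of all defects and no other arc encloses it. There are $\binom NM$ link
states \cite{masa}.

\stat{Definition 2.2.}{For $\epsilon=\pm$, the standard module $W_j^\epsilon$
is spanned by the link states, and diagrams act by concatenation. A closed loop
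gives a factor $y$ if it carries a blob and $n$ otherwise. Joining two defects
gives $0$. A blob on the first defect is replaced by $1$ if $\epsilon=+$ and by
$0$ if $\epsilon=-$.}

At $(n,y)=(2,1)$ the algebra also acts on $({\mathbb C}^2)^{\otimes N}$, whose
basis we write as words in the letters $\pm$. Here $1-e_i$ exchanges the
letters in positions $i$ and $i+1$, and $b=b_1$, where $b_i$ projects on the
words whose $i$-th letter is $+$.

\stat{Proposition 2.1.}{At $(n,y)=(2,1)$ the module $W_j^\epsilon$ is
isomorphic to the span of the words with exactly $M$ letters $-\epsilon$.}

\pf Send each arc to $|{+-}\rangle-|{-+}\rangle$, with the first letter at the
odd endpoint. Keep only the first term if the arc carries a blob. Send each
defect to $|\epsilon\rangle$. This respects the rules of Definition 2.2, so it
is a non-zero module map. The target is irreducible, since the $b_i$ separate
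the words and the permutations act transitively on them. The dimensions agree.
\finproof

\subsection{The transfer matrix}

Put $[x]=\sin\gamma x/\sin\gamma$, with $[x]=x$ at $\gamma=0$. The physical
weights are
\begin{equation}
n=[2],\qquad y=\frac{[r+1]}{[r]},\qquad
(\gamma,r)\in{\cal D}=\{0\le\gamma\le\tfrac\pi2,\ r>0,\ (r+1)\gamma<\pi\}.
\end{equation}
For $\gamma>0$ every $y>0$ occurs. The transfer matrix of \cite{js} is
\begin{equation}
T=b\,T_eT_o,\qquad T_e=\prod_{i\ \rm even}(1+e_i),\qquad
T_o=\prod_{i\ \rm odd}(1+e_i).
\end{equation}
From now on $\Lambda_N$ is its spectral radius on $W=W_j^\epsilon$. The free
boundary is the case $r=1$, $\epsilon=+$.

\stat{Proposition 2.2.}{Throughout ${\cal D}$, $\Lambda_N$ is an algebraically
simple eigenvalue of $T$.}

\pf $T$ maps $W$ into $bW$, which is spanned by the link states fixed by $b$.
In this basis $T$ dominates, entry by entry, each of the non-negative matrices
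$1,be_1,e_2,\dots,e_{N-1}$. Their off-diagonal entries are $0$, $1$ or $y$, in
a pattern that does not depend on $(n,y)$. If $T|_{bW}$ were a reducible
matrix, these operators would therefore have a common proper invariant subspace
at $(n,y)=(2,1)$. By Proposition 2.1 they act there on words beginning with
$+$. They generate $1-b_2$ and all permutations of the last $N-1$ letters, so
they act irreducibly. The Perron--Frobenius theorem now applies to $T|_{bW}$.
\finproof

\section{The reflection equation and the Bethe equations}

In this section $\gamma,\omega,\zeta$ are complex, $\sin\omega\neq0$,
$n=2\cos\gamma$ and $y=\sin(\omega+\gamma)/\sin\omega$.

\subsection{Solutions of the reflection equation}

Define
\begin{gather}
R_i(u)=\sin(\gamma-u)+\sin u\ e_i,\qquad
\check R_i(u)=R_i(u)/\sin(\gamma-u),\nonumber\\
K(u)=\kappa_-(u)(1-b)+\kappa_+(u)\,b,\qquad
\kappa_\pm(u)=\cos(2u\mp\omega)-\zeta .
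\end{gather}
Then $\check R_i(u)\check R_i(-u)=1$, $K(u)K(-u)=\kappa_+(u)\kappa_-(u)$, and
\begin{align}
R_i(u)R_{i+1}(u+v)R_i(v)&=R_{i+1}(v)R_i(u+v)R_{i+1}(u),\label{ybe}\\
R_1(u-v)K(u)R_1(u+v)K(v)&=K(v)R_1(u+v)K(u)R_1(u-v).\label{re}
\end{align}
The solution $K$ is the one of \cite{lema,doma} and of
\cite[Proposition 3.1]{doikou}. In our notation the two sides of (\ref{re})
differ by a multiple of $[e_1,b]$, which vanishes because
$\kappa_-(v)-\kappa_-(u)=2\sin(u-v)\sin(\omega+u+v)$.

\subsection{The double row transfer matrix}

Let $\tr:{\cal B}_{N+1}\to{\cal B}_N$ close the last strand, so that
$e_{N+1}Xe_{N+1}=(\tr X)\,e_{N+1}$. For $X,Y\in{\cal B}_N$ we have $\tr X=nX$
and $\tr(Xe_NY)=XY$. Given inhomogeneities $\theta_1,\dots,\theta_N$, set as in
\cite{skl,bpo}
\begin{equation}
U_0(u)=K(u),\qquad U_k(u)=R_k(u-\theta_k)\,U_{k-1}(u)\,R_k(u+\theta_k),\qquad
t(u)=\tr U_N(u).
\end{equation}
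We also need the functions
\begin{equation}
\phi(u)=\prod_{i=1}^N\sin(u-\theta_i)\sin(u+\theta_i),\qquad
a(u)=\frac{\sin(2\gamma-2u)}{\sin(\gamma-2u)}\,\phi(\gamma-u).
\end{equation}

\stat{Proposition 3.1.}{(i) The $t(u)$ commute, and $t(u)$ is a polynomial of
degree at most $N+1$ in $\cos(2u-\gamma)$.

\noindent(ii) $t(u)$ is even in $\theta_N$. Exchanging $\theta_i$ and
$\theta_{i+1}$ conjugates it by $\check R_i(\theta_i-\theta_{i+1})$.

\noindent(iii) For $u=0,\frac\pi2$ one has
$t(u)=a(u)\kappa_+(u)=a(u)\kappa_-(u)$. For $u=\pm\theta_N$,
\begin{equation}
t(u)=a(u)\,\check R_{N-1}(u-\theta_{N-1})\cdots\check R_1(u-\theta_1)\,K(u)\,
\check R_1(u+\theta_1)\cdots\check R_{N-1}(u+\theta_{N-1}).\label{scat}
\end{equation}
Moreover, for all $i$,
\begin{equation}
t(\theta_i)\,t(-\theta_i)
=a(\theta_i)\,a(-\theta_i)\,\kappa_+(\theta_i)\,\kappa_-(\theta_i).
\label{inv}
\end{equation}}

\pf Commutativity and the symmetry $t(\gamma-u)=t(u)$ are checked in appendix
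A. Since $t(u)$ is a trigonometric polynomial of degree at most $N+1$ in $2u$,
this gives (i). In (ii), evenness follows from
$\tr(e_NU_{N-1})=\tr(U_{N-1}e_N)$, and the exchange property from (\ref{ybe}).
At $u=0,\frac\pi2$ the element $K(u)$ is a scalar and the $R_k$ cancel in
pairs. Formula (\ref{scat}) follows from $R_N(0)=\sin\gamma$ and
$\tr R_N(2u)=\sin(2\gamma-2u)$. It gives (\ref{inv}) for $i=N$, and (ii) gives
the other $i$. \finproof

By (ii), the characteristic polynomial of $t(u)$ on $W$ is a symmetric
polynomial in the $\cos2\theta_i$. It is therefore a polynomial in the $N$ free
coefficients of $\phi$, viewed as a polynomial in $\cos 2u$.

\subsection{The Bethe equations}

Write $\kappa=\kappa_\epsilon$ and $A(u)=a(u)\kappa(u)$. Given
$v_1,\dots,v_M$, let
\[
\cQ(u)=\prod_{k=1}^M\sin(u-v_k)\sin(u+v_k),
\]
and let $\cQ_k$ be the same product without its $k$-th factor. The Bethe
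equations and the associated function $\tau$ are
\begin{gather}
\kappa(\tfrac\gamma2+v_k)\,\phi(\tfrac\gamma2-v_k)\,\cQ_k(v_k+\gamma)
=\kappa(\tfrac\gamma2-v_k)\,\phi(\tfrac\gamma2+v_k)\,\cQ_k(v_k-\gamma),
\label{bae}\\
\tau(u)=\frac{A(u)\,\cQ(u+\frac\gamma2)+A(\gamma-u)\,\cQ(u-\frac{3\gamma}2)}
{\cQ(u-\frac\gamma2)}.\label{tq}
\end{gather}

\stat{Definition 3.1.}{The $v_k$ are admissible if the $2M$ numbers
$\cos(2v_k\pm\gamma)$ are distinct and, for each $k$, the two numbers
$\kappa(\frac\gamma2\pm v_k)$ are not both zero.}

For an admissible solution all apparent poles of (\ref{tq}) are simple. They
cancel by (\ref{bae}) and by the symmetry $u\to\gamma-u$. Hence $\tau$ is a
polynomial of degree at most $N+1$ in $\cos(2u-\gamma)$.

\stat{Proposition 3.2.}{For every admissible solution of (\ref{bae}) and every
$u$, $\tau(u)$ is an eigenvalue of $t(u)$ on $W_j^\epsilon$.}

\pf We prove this near $\gamma=0$ and then continue analytically. The use of
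relations like (\ref{inv}) to characterize eigenvalues comes from
\cite{nic,cysw}.

{\bf 1.} Work near values of $\omega,\zeta,\theta_i$ for which the
$\cos2\theta_i$ are distinct and different from $\pm1$, and for which
$\kappa(\theta_i)$, $\kappa(-\theta_i)$ are non-zero and distinct for each $i$.
Let $\gamma$ be small. For $x\in{\mathbb C}^N$, let $\tau_x$ be the polynomial
of degree at most $N+1$ in $\cos(2u-\gamma)$ with
\[
\tau_x(0)=A(0),\qquad \tau_x(\tfrac\pi2)=A(\tfrac\pi2),\qquad
\tau_x(\theta_i)=a(\theta_i)\,x_i .
\]
By Proposition 3.1, every joint eigenvalue of the $t(u)$ is a $\tau_x$ with
\begin{equation}
x_i\,\frac{\tau_x(\theta_i+\gamma)}{a(-\theta_i)}
=\kappa(\theta_i)\,\kappa(-\theta_i),\qquad i=1,\dots,N.\label{quad}
\end{equation}
As $\gamma\to0$ we have $a(\pm\theta_i)=\mp\gamma\phi'(\theta_i)+O(\gamma^2)$
and $\tau_x(u)\to(\kappa(u)+\kappa(-u))\phi(u)$. So (\ref{quad}) is holomorphic
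at $\gamma=0$, where it becomes
\[
(x_i-\kappa(\theta_i))(x_i-\kappa(-\theta_i))=0 .
\]
Let $x^0_i=\kappa(-\theta_i)$ for $i\le M$ and $x_i^0=\kappa(\theta_i)$ for
$i>M$. By the implicit function theorem, (\ref{quad}) has exactly one solution
near $x^0$.

This solution is an eigenvalue on $W$. Indeed $(n,y)\to(2,1)$, and by
(\ref{scat}) and Proposition 3.1(ii) the commuting operators
$t(\theta_i)/a(\theta_i)$ tend to
$\kappa_-(\theta_i)(1-b_i)+\kappa_+(\theta_i)b_i$. By Proposition 2.1, $x^0$ is
a simple joint eigenvalue of these limits.

{\bf 2.} At $\gamma=0$ the equations (\ref{bae}) have the non-degenerate
solution $v_k=\theta_k$. It continues uniquely to
$v_k=\theta_k+\gamma\delta_k+O(\gamma^2)$, where
\[
\kappa(\theta_k)(\delta_k-\tfrac12)=\kappa(-\theta_k)(\delta_k+\tfrac12).
\]
In particular $\delta_k\neq\pm\frac12$. For small $\gamma\ne0$ this solution is
admissible. At $u=0,\frac\pi2,\pm\theta_i$ only the first term of (\ref{tq})
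survives. It follows that $\tau=\tau_x$ with
$x_i=\kappa(\theta_i)\cQ(\theta_i+\frac\gamma2)/\cQ(\theta_i-\frac\gamma2)$,
that $x$ solves (\ref{quad}), and that $x\to x^0$. By step 1, $\tau$ is an
eigenvalue on $W$.

{\bf 3.} The admissible $(\gamma,\omega,\zeta,v_1,\dots,v_M)$ form the
complement of a proper analytic subset of ${\mathbb C}^{M+3}$, which is
connected. The equations (\ref{bae}) are linear in $\phi$. Each involves a
non-trivial combination of the values of $\phi$ at two points, and the $2M$
points are distinct. Since $2M\le N$, they are independent conditions on the
$N$ free coefficients of $\phi$. The admissible solutions, with $\phi$
included, thus form an affine bundle over a connected base, and hence a
connected complex manifold. The holomorphic function $\det_W(t(u)-\tau(u))$
vanishes on an open subset of it by step 2. So it vanishes everywhere.
\finproof

\noindent$\blacklozenge$ {\it The square lattice:} For $(\gamma,r)\in{\cal D}$
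with $\gamma>0$, choose
\begin{equation}
\omega=r\gamma,\qquad \zeta=\cos(\omega+\tfrac\gamma2),\qquad
\theta_i=(-1)^{N-i}\tfrac\gamma4 .\label{spec}
\end{equation}
Then $\kappa_\pm(u)=2\sin(\frac\gamma4\pm u)\sin(\omega+\frac\gamma4\mp u)$, so
$K(\frac\gamma4)$ is a non-zero multiple of $b$. Also $\check R_i(0)=1$ and
$\check R_i(\frac\gamma2)=1+e_i$. By (\ref{scat}), $t(\frac\gamma4)$ is
$a(\frac\gamma4)\kappa_+(\frac\gamma4)$ times $T_ebT_o$ or $T_obT_e$. Both have
the same characteristic polynomial as $T$. As $\phi$ vanishes to order $N\ge2$
at $\frac\gamma4$, each admissible solution gives the eigenvalue
\begin{equation}
\Lambda=\lim_{u\to\gamma/4}\
\frac{\kappa(u)\,\cQ(u+\frac\gamma2)}
{\kappa_+(\frac\gamma4)\,\cQ(u-\frac\gamma2)}\label{eig}
\end{equation}
of $T$.

\section{The leading eigenvalue}

We keep (\ref{spec}), fix $j$ and $\epsilon$, and take $N\equiv j$ (mod 2)
large. Set
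\begin{equation}
\alpha=j(\pi-\gamma)-\epsilon r\gamma,\qquad\mbox{so that}\qquad
h_{r,r+\epsilon j}-\frac c{24}=\frac{\alpha^2}{4\pi(\pi-\gamma)}-\frac1{24}.
\label{alpha}
\end{equation}

\subsection{The Bethe roots}

For real $p$ with $|p|\gamma<\pi$ let
\[
\vt_p(\lambda)=2\arctan(\cot p\gamma\,\tanh\gamma\lambda),\qquad
e^{i\vt_p(\lambda)}=\frac{[p+i\lambda]}{[p-i\lambda]} .
\]
This means $2\arctan(\lambda/p)$ at $\gamma=0$, and $\pi\sgn\lambda$ at $p=0$.
For $p\ne0$ it is jointly continuous in $\gamma$, $p$ and
$\lambda\in[-\infty,\infty]$. We have $\vt_p(\infty)=\pi-2p\gamma$ for $p\ge0$,
and $\vt_{-p}=-\vt_p$ for $p>0$.

We look for roots $v_k=i\gamma\lambda_k$ with $0<\lambda_1<\dots<\lambda_m$.
Either $m=M$, or $m=M-1$ and there is one boundary root $v_M=\gamma\eta$. There
are three cases:
\[
\begin{array}{llll}
{\rm (A)}&\epsilon=+,\ r\ge\frac14:&m=M,&
\beta_0=\vt_{r-1/4}-\vt_{3/4};\\[1mm]
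{\rm (B)}&\epsilon=+,\ r<\frac14:&m=M-1,\ \eta\in J,&
\beta_0=\vt_{r-1/4}-\vt_{3/4}-\vt_{1+\eta}-\vt_{1-\eta};\\[1mm]
{\rm (C)}&\epsilon=-:&m=M-1,\ \eta=\frac14,&
\beta_0=-\vt_{1/4}-\vt_{r+3/4}-\vt_{5/4}-\vt_{3/4}.
\end{array}
\]
In (B), $J\subset(0,\frac14)$ is a fixed compact interval with
$\eta_0=\frac14-r$ in its interior. For $\gamma>0$ all these configurations are
admissible. Put $\lambda_0=0$, $\lambda_{-k}=-\lambda_k$ and
\begin{gather}
\psi=\vt_{1/4}+\vt_{3/4},\qquad
\beta(\lambda)=\beta_0(\lambda)+\vt_1(\lambda)+\vt_1(2\lambda),\nonumber\\
2\pi z(\lambda)=N\psi(\lambda)+\beta(\lambda)
-\sum_{l=-m}^m\vt_1(\lambda-\lambda_l).\label{count}
\end{gather}
The equations (\ref{bae}) with $k\le m$ say that $z(\lambda_k)$ is an integer.
We impose
\begin{equation}
z(\lambda_k)=k,\qquad k=1,\dots,m.\label{log}
\end{equation}
Letting $\lambda\to\infty$ in (\ref{count}) gives, in all three cases,
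\begin{equation}
z(\infty)=m+\frac12+\frac\alpha\pi .\label{zinf}
\end{equation}

In case (C) the equation for $v_M$ holds automatically, since
$\phi(\frac\gamma4)=\kappa_-(\frac\gamma4)=0$. In case (B) it reads
\begin{equation}
[\eta-\eta_0]=-\frac{[\frac34+\eta][\eta+\eta_0]}{[\frac34-\eta]}
\left(\frac{[\frac14-\eta][\frac34-\eta]}{[\frac14+\eta][\frac34+\eta]}\right)^N
\prod_{k=1}^m\left|\frac{[1+\eta+i\lambda_k]}{[1-\eta+i\lambda_k]}\right|^2 .
\label{bound}
\end{equation}
Each modulus in the product is at most
$[1+\eta]/[1-\eta]\le[\frac34+\eta]/[\frac34-\eta]$, and $2m\le N$. So the
right side of (\ref{bound}) is exponentially small in $N$, uniformly in
$\gamma$, $\eta\in J$ and the $\lambda_k$.

The eigenvalue (\ref{eig}) becomes
\begin{equation}
\Lambda=\Lambda_*\exp\sum_{k=1}^m g(\lambda_k),\qquad
g(\lambda)=\log\left|\frac{[\frac34+i\lambda]}{[\frac14+i\lambda]}\right|^2
=\int_{1/4}^{3/4}\vt_p'(\lambda)\,dp ,\label{eig2}
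\end{equation}
where $\Lambda_*$ equals $1$ in case (A),
$[\frac34-\eta][\frac34+\eta]/([\frac14-\eta][\frac14+\eta])$ in case (B), and
$1+y$ in case (C).

\stat{Proposition 4.1.}{Let $(\gamma,r)\in{\cal D}$. For all large $N$ the
system (\ref{log}), together with (\ref{bound}) in case (B), has a solution for
which (\ref{eig2}) equals $\Lambda_N$.}

\pf We deform to the free fermion point, in the spirit of Yang and Yang
\cite{yy}. Join $(\gamma,r)$ to a point $(\frac\pi2,r_0)$ by a path in
${\cal D}$ on which $\gamma>0$ except possibly at the start. If $\epsilon=+$
and $r\le\frac14$, keep $r$ constant. Otherwise take $r_0=\frac12$, keeping
$r>\frac14$ if $\epsilon=+$.

{\bf 1.} Along the path, the solutions stay in a compact subset of the interior
of their domain. Two roots cannot merge, because $z$ takes different values at
them. The root $\lambda_1$ cannot reach $0$, because $z(0^+)\le\frac12$. For
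large $N$, (\ref{bound}) keeps $\eta$ away from the ends of $J$. Suppose
finally that along a sequence the largest $d\ge1$ roots tend to infinity while
the others stay bounded. Average their equations (\ref{log}). The terms
$\vt_1(\lambda_k-\lambda_l)$ between two such roots cancel, and in the limit
\[
z(\infty)+\frac{d(\pi-2\gamma)}{2\pi}=m-\frac{d-1}2 .
\]
By (\ref{zinf}) this says $\alpha+d(\pi-\gamma)=0$. That is impossible, since
$\alpha\ge-r\gamma>-(\pi-\gamma)$.

{\bf 2.} At $\gamma=\frac\pi2$ the equations decouple. Appendix B shows that
they have exactly one solution, that each scalar equation changes sign there,
and that the corresponding eigenvalue is $\Lambda_N$. The Brouwer degree of the
system is therefore $\pm1$.

{\bf 3.} We use the Leray--Schauder theorem \cite{ls}: if a homotopy of maps on
a bounded domain of ${\mathbb R}^d$ has non-zero degree and no zeros on the
boundary, then a connected set of zeros meets both ends of the homotopy. Assume
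first that $\gamma>0$ on the whole path. On such a connected set, (\ref{eig2})
is a continuous eigenvalue of $T$ by Proposition 3.2. The subset where it
equals $\Lambda_N$ is closed. It is open by Proposition 2.2 and non-empty by
step 2, so it is the whole set. If the path starts at $\gamma=0$, apply this to
its subpaths and pass to the limit using step 1. \finproof

\subsection{The counting function}

From now on $(\gamma,r)$ is fixed with $\gamma<\frac\pi2$, and the roots are
those of Proposition 4.1. The letter $C$ denotes constants independent of $N$.
As in \cite{dvw} we compare $z$ with the step function of the roots:
\begin{equation}
\nu(\lambda)=\frac12\sum_{l=-m}^m\sgn(\lambda-\lambda_l),\qquad s=\nu-z .
\end{equation}
The function $s$ is odd. It jumps from $-\frac12$ to $\frac12$ at each
$\lambda_k$ with $k\neq0$, and $s(\infty)=-\alpha/\pi$.

The Fourier transform of $\vt_p'/2\pi$, for $p>0$, is
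$\sinh((\frac\pi{2\gamma}-p)\xi)/\sinh(\frac{\pi\xi}{2\gamma})$. Here and below
the case $\gamma=0$ is read as a limit. Let ${\cal K}=\vt_1'/2\pi$. The inverse
of the operator $1+{\cal K}*$ is $1-G*$, where
\begin{equation}
\hat G(\xi)=\frac{1}{2\cosh\frac\xi2}\
\frac{\sinh((\frac\pi{2\gamma}-1)\xi)}{\sinh((\frac\pi{2\gamma}-\frac12)\xi)},
\qquad \hat G(0)=\frac{\pi-2\gamma}{2(\pi-\gamma)}\le\frac12 .\label{G}
\end{equation}
Both factors are transforms of positive functions. Thus $G$ is smooth, even and
positive, and $\int(1+|\lambda|)|G'|<\infty$. The transforms of
$\psi'-G*\psi'$ and $g-G*g$ are $2\pi\cosh\frac\xi4/\cosh\frac\xi2$ and
$2\pi\sinh\frac\xi4/(\xi\cosh\frac\xi2)$. Inverting them gives
\begin{equation}
(\psi-G*\psi)'=2\pi\rho,\qquad (g-G*g)'=-2\pi w\rho,\label{dress}
\end{equation}
where
\[
\rho(\lambda)=\frac{\sqrt2\cosh\pi\lambda}{\cosh2\pi\lambda},\qquad
w(\lambda)=\tanh\pi\lambda .
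\]
Equation (\ref{count}) can be written as
\begin{equation}
\nu+{\cal K}*\nu=\frac{N\psi+\beta}{2\pi}+s.\label{lin}
\end{equation}
Applying $1-G*$ we obtain
\begin{equation}
z(\lambda)=N\int_0^\lambda\rho+B(\lambda)-(G*s)(\lambda),\qquad
B=\frac{\beta-G*\beta}{2\pi}.\label{nlie}
\end{equation}
The function $B$ is bounded. It is smooth, except for an upward jump at $0$
when $\epsilon=+$ and $r=\frac14$. Away from $0$, $|B'|$ is dominated by a
bounded integrable function independent of $N$.

\stat{Proposition 4.2.}{The functions $s$ are bounded uniformly in $N$. As
$N\to\infty$, $s\to0$ and $s^2\to\frac1{12}$ in the weak$^*$ topology of
$L^\infty({\mathbb R})$.}

\pf Let $\sigma=\sup|s|$, and assume $\sigma\ge2$. For
$\lambda_k<\lambda<\lambda_{k+1}$ we have
\begin{equation}
s(\lambda)=\tfrac12+z(\lambda_k)-z(\lambda)
=-\tfrac12+z(\lambda_{k+1})-z(\lambda).\label{two}
\end{equation}
For $\lambda>\lambda_m$ the second expression is replaced by
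$s(\infty)+z(\infty)-z(\lambda)$. The first term in (\ref{nlie}) is increasing.
Dropping it gives an upper bound for $s(\lambda)$ from the first expression and
a lower bound from the second. Since $|G*s|\le\sigma/2$, and
$(G*s)(\infty)=\hat G(0)s(\infty)$ does not depend on $N$, we get
\begin{equation}
\sigma\le C+\frac\sigma2+\max_k|(G*s)(\lambda_k)| .\label{sig}
\end{equation}
By (\ref{nlie}) we also have $z(\mu)-z(\lambda)\ge-C(1+\sigma)(\mu-\lambda)$
for $\lambda<\mu$. Hence (\ref{two}) gives a $\delta>0$, independent of $N$,
such that $s\le1+\sigma/2$ on $(\lambda_k,\lambda_k+\delta)$ and
$s\ge-1-\sigma/2$ on $(\lambda_k-\delta,\lambda_k)$. Therefore
\[
|(G*s)(\lambda_k)|\le\frac\sigma2-\Big(\frac\sigma2-1\Big)\int_0^\delta G .
\]
Inserting this in (\ref{sig}) bounds $\sigma$.

Now fix $\Omega>0$. By (\ref{nlie}), $z'=N\rho+O(1)$, so $z$ is increasing on
$[0,\Omega+1]$ for large $N$. Suppose that some integer $1\le k\le z(\Omega)$
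were not attained at a root $\lambda_k\le\Omega+1$. Then
$s(\Omega+1)<z(\Omega)-z(\Omega+1)$, which contradicts the bound on $\sigma$
for large $N$. So $s=\lfloor z\rfloor+\frac12-z$ almost everywhere on
$(0,\Omega)$. Consecutive roots there are $O(1/N)$ apart. Between them, $s$ is
within $o(1)$ of the linear function going from $\frac12$ to $-\frac12$. Both
limits follow. \finproof

\subsection{The finite size correction}

\stat{Proposition 4.3.}{Let $(\gamma,r)\in{\cal D}$ with $\gamma<\frac\pi2$,
and let $j\ge0$, $\epsilon=\pm$. As $N\to\infty$ with $N\equiv j$ (mod 2), the
leading eigenvalue of $T$ on $W_j^\epsilon$ satisfies
\begin{equation}
\log\Lambda_N=Nf+f_s-\frac{2\pi}N\Big(h_{r,r+\epsilon j}-\frac c{24}\Big)
+o(N^{-1}),
\end{equation}
with $c$ and $h_{r,s}$ given by (\ref{kac}), and
\begin{equation}
f=\frac12\int_{\mathbb R} w\rho\,\psi,\qquad
f_s=\log\Lambda_*-\frac{g(0)}2+\frac12\int_{\mathbb R} w\rho\,\beta .
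\end{equation}
In case (B), $f_s$ is evaluated at $\eta=\eta_0$.}

\pf We have $2\sum_{k=1}^mg(\lambda_k)+g(0)=-\int g'\nu$. Solve (\ref{lin}) for
$\nu$ and use (\ref{dress}). Then (\ref{eig2}) gives
\begin{equation}
\log\Lambda_N=Nf+f_s+\frac\pi N I_N,\qquad I_N=\int N\rho\,w\,s .\label{IN}
\end{equation}
In case (B) there is an additional, exponentially small error from replacing
$\eta$ by $\eta_0$.

By (\ref{nlie}), $N\rho=z'-B'+G'*s$ for $\lambda\ne0$. We insert this in $I_N$
and evaluate the three terms on $[-\Omega,\Omega]$, letting $\Omega\to\infty$
at fixed $N$. The computation is a real variable form of the dilogarithm
argument of \cite{kbp,ddv}.

The function $s^2$ is continuous for $\lambda\neq0$, and $(s^2)'=-2sz'$ between
the roots. Since $w(0)=0$, integration by parts gives
\begin{equation}
\int w\,s\,z'=-s(\infty)^2+\frac12\int w's^2 .\label{t1}
\end{equation}
The term with $G'$ is a double integral over $|\lambda|<\Omega$ and
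$\mu\in{\mathbb R}$. The part with $|\mu|<\Omega$ can be symmetrized, because
$G'$ is odd. The part with $\mu>\Omega$ tends to
\[
s(\infty)^2\iint_{\lambda<0<\mu}G'(\lambda-\mu)\,d\lambda\,d\mu
=\tfrac12\,\hat G(0)\,s(\infty)^2 ,
\]
and the part with $\mu<-\Omega$ has the same limit. Thus
\begin{equation}
\int w\,s\,(G'*s)=\hat G(0)\,s(\infty)^2+\frac12\iint
(w(\lambda)-w(\mu))\,G'(\lambda-\mu)\,s(\lambda)s(\mu)\,d\lambda\,d\mu .
\label{t2}
\end{equation}
The kernel in (\ref{t2}) is integrable on ${\mathbb R}^2$, since
$\int|w(\lambda)-w(\lambda-x)|\,d\lambda=2|x|$.

Now let $N\to\infty$ and apply Proposition 4.2. The double integral in
(\ref{t2}) and the term $\int wB's$ tend to zero. The last term of (\ref{t1})
tends to $\frac1{12}$. With (\ref{G}) and $s(\infty)=-\alpha/\pi$ we find
\[
I_N\to\frac1{12}-(1-\hat G(0))\,\frac{\alpha^2}{\pi^2}
=\frac1{12}-\frac{\alpha^2}{2\pi(\pi-\gamma)} .
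\]
Together with (\ref{IN}) and (\ref{alpha}) this is the claim. \finproof

Consider finally a rectangle of the square lattice with $L$ columns and $\ell$
rows of vertices, and free boundary. The self-dual random cluster model gives a
set of edges $E$ the weight $Q^{k(E)+|E|/2}$, where $k(E)$ is the number of
clusters. Let $Z_{L,\ell}$ be the total weight. Let $P_{L,\ell}(k)$ be the
probability that at least $k$ distinct clusters join the bottom row to the top
row.

\stat{Corollary:}{Let $0<Q\le4$ and $k\ge1$. Take $f$ and $f_s$ at $r=1$,
$j=0$, $\epsilon=+$. As $L\to\infty$,
\begin{align}
\lim_{\ell\to\infty}\frac1\ell\log Z_{L,\ell}
&=L\,(2f+\log n)+f_s+\frac{\pi c}{24L}+o(L^{-1}),\\
-\lim_{\ell\to\infty}\frac1\ell\log P_{L,\ell}(k)
&=\frac{k\,(k(\pi-\gamma)-\gamma)}{L}+o(L^{-1}).\label{cross}
\end{align}}

\pf Put $N=2L$. By Euler's formula the weight of $E$ is $n^{L\ell}$ times a
factor $n$ for each loop on the medial lattice \cite{bkw}. The sets $E$
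correspond to the terms in the expansion of $T_e(T_oT_e)^{\ell-1}$. Closing
such a diagram at the top and bottom adds at most $N$ loops. The diagram has
two through lines for each crossing cluster. It acts non-trivially on
$W_{2k}^+$ exactly when it has at least $2k$ through lines. For $y=n$ and
$\epsilon=+$, blobs do not affect the column sums of a matrix. So the weight of
the event is $n^{L\ell}$ times the sum of the entries of $T^\ell$ on
$W_{2k}^+$, up to a factor bounded above and below uniformly in $\ell$. For
$k=0$ the same holds for $Z_{L,\ell}$. Apply Proposition 4.3 with $h_{1,1}=0$
and $\pi h_{1,1+2k}=k(k(\pi-\gamma)-\gamma)$. \finproof

For bond percolation $\gamma=\pi/3$, and the rate in (\ref{cross}) is
$\pi k(2k-1)/(3L)$. This is the value predicted by Cardy \cite{cardy2}. Bounds
of order $k^2/L$ go back to Aizenman \cite{aiz}.

\section{Comments}

The sector enters the $1/N$ term only through (\ref{zinf}), that is through
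infinite spectral parameter. In the same limit the double row transfer matrix
reduces to a boundary charge of the kind studied in \cite{doikou}. By
(\ref{tq}), the coefficient of $\cos^{N+1}(2u-\gamma)$ in $\tau(u)$ is
$2^{1-N}\cos\alpha$. The eigenvalue of the charge thus fixes $\alpha$ up to a
sign and a multiple of $2\pi$, and Proposition 4.1 selects the branch that
belongs to the leading state.

We have treated only the leading eigenvalue of each sector. To obtain the full
Virasoro characters of \cite{js} one would have to control complex roots as
well. In the Corollary the length tends to infinity before the width, and no
claim is made about conformal invariance in general domains. The model with
blobs on both sides \cite{djs} is a natural next case. Its sector without
defects has no polynomial $\cQ$ for generic weights, so it would need a
replacement for section 3.3.

\appendix

\section{Appendix}

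We verify the two standard properties used in Proposition 3.1(i), following
\cite{skl,bpo}.

\medskip\noindent$\blacklozenge$ {\it Commutativity:} Write $R=R_{N+1}$. By
(\ref{ybe}) and induction, (\ref{re}) holds with $U_N,R$ in place of $K,R_1$.
For $X,Y\in{\cal B}_{N+1}$, expanding both factors $R$ and closing the last two
strands gives
\[
\tr\tr\big(X\,R(x)\,Y\,R(2\gamma-x)\big)=\sin x\,\sin(2\gamma-x)\,\tr X\,\tr Y .
\]
Take $X=U_N(u)$, $Y=U_N(v)$ and $x=u+v$. The double closure is invariant under
conjugation by $R(u-v)$, which commutes with $R(2\gamma-x)$. By the reflection
equation this conjugation exchanges $X$ and $Y$. Hence $t(u)t(v)=t(v)t(u)$.

\medskip\noindent$\blacklozenge$ {\it Crossing:} We show that
\begin{equation}
e_{k+1}\,U_k(u)\,R_{k+1}(2u-\gamma)=\sin2u\ e_{k+1}\,U_k(\gamma-u).\label{cr}
\end{equation}
For $k=0$ write $K(u)=\kappa_-(u)+2\sin\omega\sin2u\ b$. The claim then reduces
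to
\[
\kappa_-(u)+2\sin(\omega+\gamma)\sin(2u-\gamma)=\kappa_-(\gamma-u).
\]
For the induction step put $v=\gamma-u+\theta_k$ and
$\varrho=R_k(v)R_k(-v)$, a scalar. We use (\ref{ybe}) and the identity
$e_{k+1}R_k(x)=e_{k+1}e_kR_{k+1}(\gamma-x)$. The left side of (\ref{cr}),
multiplied on the right by $R_k(-v)$, equals
\begin{align*}
&e_{k+1}R_k(u-\theta_k)R_{k+1}(-v)\,U_{k-1}(u)\,R_k(2u-\gamma)R_{k+1}(u+\theta_k)\\
&\qquad=\varrho\ e_{k+1}e_k\,U_{k-1}(u)\,R_k(2u-\gamma)R_{k+1}(u+\theta_k)\\
&\qquad=\varrho\,\sin2u\ e_{k+1}R_k(\gamma-u-\theta_k)\,U_{k-1}(\gamma-u).
\end{align*}
Multiplying by $R_k(v)$ gives (\ref{cr}). Finally take $k=N$ and multiply on
the right by $e_{N+1}$. Since $R_{N+1}(2u-\gamma)e_{N+1}=\sin2u\ e_{N+1}$, we
obtain $t(u)=t(\gamma-u)$.

\section{Appendix}

Here we carry out step 2 in the proof of Proposition 4.1. We have
$\gamma=\frac\pi2$, $0<\omega\le\frac\pi4$ and
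$\zeta=\cos(\omega+\frac\pi4)\ge0$. Put $\chi=1/\sqrt2$, $X=\cos2v$ and
$Y=\sin2v$. Since $\cQ_k(v+\frac\pi2)=\cQ_k(v-\frac\pi2)$, for admissible roots
the equations (\ref{bae}) become $P(\epsilon X_k)=0$, where
\[
P(X)=\frac{(\chi+Y)^N(X\sin\omega-\zeta+Y\cos\omega)
-(\chi-Y)^N(X\sin\omega-\zeta-Y\cos\omega)}{Y}.
\]
As $Y^2=1-X^2$, this is a non-zero polynomial of degree at most $N$. For real
$|X|>1$ take $Y=i\sqrt{X^2-1}$. Then $P$ vanishes when the argument of the
first term of the numerator is a multiple of $\pi$. We find the following
roots.

\begin{itemize}
\item On $X>1$ the argument starts at $0$, $\frac\pi2$ or $\pi$, according as
$r>\frac14$, $r=\frac14$ or $r<\frac14$. It ends at $(N+1)\frac\pi2-\omega$.
This gives $\lfloor N/2\rfloor$ roots, or one fewer if $r<\frac14$. In that
case (\ref{bound}) changes sign on $J$ and supplies a root
$\cos\pi\eta\in(\chi,1)$.
\item On $X<-1$, after a change of sign, the argument runs from $0$ to
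$(N-1)\frac\pi2+\omega$. This gives $\lfloor(N-1)/2\rfloor$ roots.
\item $X=-\chi$ is a root, as one sees by taking $Y=\chi$.
\end{itemize}

These are $N$ distinct roots, so they are simple and there are no others. In
particular each equation (\ref{log}), and (\ref{bound}) in case (B), has
exactly one solution and changes sign there. In all three cases the solution
consists of the $M$ smallest positive roots of $P(\epsilon X)$.

No two roots of $P$ are opposite. Indeed $P(X)=P(-X)=0$ with $X\ne0,\pm1$ would
force $(\chi+Y)^N=(\chi-Y)^N=0$. Moreover $\cos(2v\pm\frac\pi2)=\mp Y$, and the
two numbers $\kappa(\frac\pi4\pm v)$ differ by $2Y\cos\omega$. So every choice
of $M$ roots of $P(\epsilon X)$ is admissible. With $X=\cos(2u-\gamma)$, the
corresponding $\tau$ is a fixed non-zero function times
$\prod_k(X_k+X)/(X_k-X)$. These $\binom NM=\dim W$ functions are distinct. By
Proposition 3.2 they exhaust the spectrum of $t(u)$ for generic $u$, and hence
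for all $u$.

By (\ref{eig}), for $\epsilon=+$ the eigenvalues of $T$ are
$\prod_k(X_k+\chi)/(X_k-\chi)$. For $\epsilon=-$ the eigenvalue is zero unless
the root $\chi$ is chosen. If it is chosen, the eigenvalue is $1+y$ times the
same product over the other roots. A factor has modulus less than $1$ if
$X_k<0$. It is greater than $1$, and decreasing in $X_k$, if $X_k>\chi$. The
$M$ smallest positive roots therefore give the eigenvalue of largest modulus,
which is $\Lambda_N$.

\begin{thebibliography}{99}
\small
\bibitem{cardy} J.L. Cardy, J. Phys. A17 (1984) L385; Nucl. Phys. B240 (1984)
514.
\bibitem{bcn} H.W.J. Bl\"ote, J.L. Cardy and M.P. Nightingale, Phys. Rev. Lett.
56 (1986) 742; I. Affleck, Phys. Rev. Lett. 56 (1986) 746.
\bibitem{bkw} R.J. Baxter, S.B. Kelland and F.Y. Wu, J. Phys. A9 (1976) 397.
\bibitem{saba} H. Saleur and M. Bauer, Nucl. Phys. B320 (1989) 591.
\bibitem{js} J.L. Jacobsen and H. Saleur, {\it Conformal boundary loop models},
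Nucl. Phys. B788 (2008) 137.
\bibitem{nrg} A. Nichols, V. Rittenberg and J. de Gier, J. Stat. Mech. (2005)
P03003.
\bibitem{hqb} C.J. Hamer, G.R.W. Quispel and M.T. Batchelor, J. Phys. A20
(1987) 5677.
\bibitem{owba} A.L. Owczarek and R.J. Baxter, J. Phys. A22 (1989) 1141.
\bibitem{mkp} A. Morin-Duchesne, A. Kl\"umper and P.A. Pearce, J. Stat. Mech.
(2017) 083101.
\bibitem{cgjs} D. Chernyak, A.M. Gainutdinov, J.L. Jacobsen and H. Saleur,
SIGMA 19 (2023) 046.
\bibitem{pera} P.A. Pearce and J. Rasmussen, J. Stat. Mech. (2007) P02015.
\bibitem{koz} K.K. Kozlowski, {\it On condensation properties of Bethe roots
associated with the XXZ chain}, Commun. Math. Phys. 357 (2018) 1009.
\bibitem{dkkmt} H. Duminil-Copin, K.K. Kozlowski, D. Krachun, I. Manolescu and
T. Tikhonovskaia, {\it On the six-vertex model's free energy}, Commun. Math.
Phys. 395 (2022) 1383.
\bibitem{dklm} H. Duminil-Copin, K.K. Kozlowski, P. Lammers and I. Manolescu,
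{\it Gaussian free field convergence of the six-vertex model with
$-1\le\Delta\le-\frac12$}, preprint.
\bibitem{doikou} A. Doikou, {\it From affine Hecke algebras to boundary
symmetries}, Nucl. Phys. B725 (2005) 493.
\bibitem{lema} D. Levy and P.P. Martin, J. Phys. A27 (1994) L521.
\bibitem{doma} A. Doikou and P.P. Martin, J. Phys. A36 (2003) 2203.
\bibitem{masa} P.P. Martin and H. Saleur, Lett. Math. Phys. 30 (1994) 189.
\bibitem{skl} E.K. Sklyanin, J. Phys. A21 (1988) 2375.
\bibitem{bpo} R.E. Behrend, P.A. Pearce and D.L. O'Brien, J. Stat. Phys. 84
(1996) 1.
\bibitem{nic} G. Niccoli, J. Stat. Mech. (2012) P10025.
\bibitem{cysw} J. Cao, W.-L. Yang, K. Shi and Y. Wang, Nucl. Phys. B877 (2013)
152.
\bibitem{yy} C.N. Yang and C.P. Yang, Phys. Rev. 150 (1966) 321.
\bibitem{ls} J. Leray and J. Schauder, Ann. Sci. \'Ecole Norm. Sup. 51 (1934)
45.
\bibitem{dvw} H.J. de Vega and F. Woynarovich, Nucl. Phys. B251 (1985) 439.
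\bibitem{kbp} A. Kl\"umper, M.T. Batchelor and P.A. Pearce, J. Phys. A24 (1991)
3111.
\bibitem{ddv} C. Destri and H.J. de Vega, Phys. Rev. Lett. 69 (1992) 2313.
\bibitem{cardy2} J.L. Cardy, J. Phys. A31 (1998) L105.
\bibitem{aiz} M. Aizenman, Nucl. Phys. B485 (1997) 551.
\bibitem{djs} J. Dubail, J.L. Jacobsen and H. Saleur, Nucl. Phys. B813 (2009)
430.
\end{thebibliography}

\end{document}
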